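# Singularities of Dynkin, enhanced and exotic orbit closures, and a tableau formula for all double Kostka polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that orbit closures of representations of all Dynkin quivers, including type E, are normal and Cohen–Macaulay in every characteristic. In characteristic zero they have rational singularities and their ideals are generated by rank conditions. Related weight estimates prove the normality of all orbit closures in the enhanced and exotic nilpotent cones, whose local intersection cohomology is given by the double Kostka polynomials. We also give a Lascoux–Schützenberger type formula for every double Kostka polynomial.

## 1. Results

Liu and Shoji [LS] study the double Kostka polynomials $K_{\lambda,\mu}(t)$ through tableaux and a Hall bimodule. Behind this bimodule, as behind the Hall algebra of a Dynkin quiver, lies a family of orbit closures. Two basic questions have remained open. Are these varieties normal and Cohen–Macaulay? Is there a positive tableau formula for every $K_{\lambda,\mu}(t)$? We answer both.

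### Dynkin quivers

Normality, Cohen–Macaulayness and rational singularities are known in types A and D [ADK, LM, BZ]. Type E is a long-standing open problem; see [Z3]. There the orbit closures were known to be unibranch [Z1] and regular in codimension two [Z2], and the full statement was known for special orbits [Su, LW]. That rank conditions generate the ideal was known in type A [LM, RZ].

Let $k$ be an algebraically closed field. A finite-dimensional basic $k$-algebra is *representation-directed* if it has finitely many indecomposable modules and its Auslander–Reiten quiver has no oriented cycle. Path algebras of Dynkin quivers are examples. Write $h(C,N)=\dim\operatorname{Hom}(C,N)$.

**Theorem A.** *Let $A$ be representation-directed, let $M$ be an $A$-module of dimension vector $d$, and let $X\subset\operatorname{Rep}(A,d)$ be the closure of its orbit.*

1. *$X$ is normal and Cohen–Macaulay. It has a resolution $\pi:Z\to X$ with $R\pi_*\mathcal O_Z=\mathcal O_X$ and $R^{>0}\pi_*\omega_Z=0$. In characteristic zero it therefore has rational singularities.*
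2. *In characteristic zero, the ideal of $X$ is generated by the minors of size $h(P^0,M)-h(C,M)+1$ of the maps $\operatorname{Hom}(P^0,N)\to\operatorname{Hom}(P^1,N)$. Here $N$ is the universal representation, and $P^1\to P^0\to C$ runs over the minimal projective presentations of the indecomposables.*

### Enhanced and exotic nilpotent cones

Work over $\mathbb C$. The *enhanced* cone consists of the pairs $(x,v)\in\operatorname{End}(V)\times V$ with $x$ nilpotent, where $\dim V=n$ and the group is $GL(V)$. For the *exotic* cone, $V$ is symplectic of dimension $2n$, $x$ is also self-adjoint, and the group is $Sp(V)$. In both cases the orbits are indexed by double partitions $\lambda=(\lambda';\lambda'')$ of $n$.

Achar, Henderson and Jones conjectured that enhanced orbit closures are normal [AHJ, Conjecture 1.1]. They proved regularity in codimension one and some special cases. The orbits with $v=0$ are covered by Kraft–Procesi [KP] in the enhanced case and by Ohta [O] in the exotic case.

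**Theorem B.** *Every enhanced nilpotent orbit closure is normal and has rational singularities. Every exotic nilpotent orbit closure is normal and Cohen–Macaulay.*

### Tableaux

Take alphabets $X^{(i)}$ and parameters $t_i$ for $i\in\mathbb Z/r$. For a function $f$ symmetric in each alphabet, define
$$f[X^{(i)}-z,\;X^{(i+1)}+t_iz]=\sum_{d\ge0}z^dg_d,\qquad H^{(i)}_mf=\sum_{d\ge0}h_{m+d}[X^{(i)}]\,g_d. \tag{1}$$
For $r=1$ both substitutions are made in the same alphabet. These are the cyclic quiver currents of Orr and Shimozono [OS1, OS2].

Fix $i_1,\dots,i_p\in\mathbb Z/r$ and integers $m_1,\dots,m_p\ge0$ such that $m_k\ge m_l$ whenever $k<l$ and $i_k=i_l$. Expand
$$H^{(i_1)}_{m_1}\cdots H^{(i_p)}_{m_p}1=\sum_\lambda K_\lambda\prod_i s_{\lambda^{(i)}}[X^{(i)}].$$
The sequence $(i_k)=(0,1,\dots,r-1,0,1,\dots)$ gives the Kostka–Shoji polynomials [FI, Sh, OS1]. In particular, for $r=2$, $t_0=t_1=t$ and $(m_k)=(\mu'_1,\mu''_1,\mu'_2,\mu''_2,\dots)$, we have $K_\lambda=K_{\lambda,\mu}(t)$.

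Let $T=(T^{(i)})$ be an $r$-tuple of semistandard tableaux containing altogether $m_k$ letters $k$. For $k=1,\dots,p$, put $i=i_k$ and do the following.

- Require that all letters $k$ lie in $T^{(i)}$. Its first row, possibly empty, is then $k^{m_k}u_k$ for a word $u_k$.
- Delete this row. Then replace $T^{(i+1)}$ by the plactic product $u_k\cdot T^{(i+1)}$.

Call $T$ *admissible* if all $p$ requirements hold, and put $\operatorname{wt}T=\prod_kt_{i_k}^{|u_k|}$.

**Theorem C.** *$K_\lambda=\sum\operatorname{wt}T$, summed over the admissible $T$ of shape $\lambda$.*

For example, take $\lambda=(2;1)$ and $\mu=(1;1^2)$, so that $(m_k)=(1,1,0,1)$. The admissible pairs are $(12\,|\,4)$ and $(14\,|\,2)$. They give $t^3+t$, as in the table of [LS].

For $r=1$ the exponent is the Lascoux–Schützenberger charge. Liu and Shoji found a formula for $r=2$ and $\mu'=\varnothing$. It was extended in [OS2] to rectangular weights concentrated at one vertex. Orr and Shimozono [OS1] conjectured positivity for arbitrary sequences $(i_k)$ and proposed a catabolism rule; Theorem C proves that positivity by a rule of this kind. For the Kostka–Shoji sequence, positivity without a formula was known [FI, Hu].

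### Method and scope

The resolution in Theorem A comes from [Z1, CFR, CS]. The new point is that it is a complete intersection in a tower of Grassmannians, and that the Auslander–Reiten multiplicity formula places the weights of its Koszul complex in the range where Grassmannians have no higher cohomology. Such weight bounds are in the spirit of Teleman's quantization theorem [T].

For Theorem B we combine the column removal of [KP, AHJ] with a new inductive bound on the weights of syzygies. Theorem C adapts the Demazure crystal method that Blasiak, Morse and Pun [BMP] developed for one vertex.

We do not treat representation-finite algebras with cycles in their Auslander–Reiten quiver. We also do not prove that the exotic singularities are rational.

## 2. Towers of Grassmannians

For a weakly decreasing integer sequence $\chi$, let $S_\chi$ denote the induced (dual Weyl) module of highest weight $\chi$.

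**Lemma 2.1.** *Let $\mathcal A$ be a vector bundle of rank $v+r$, and let $g$ be the projection from its Grassmann bundle of rank $v$ quotients $\mathcal V$. Suppose $\chi_v\ge-r$. Then $Rg_*S_\chi\mathcal V$ is $S_\chi\mathcal A$ in degree zero if $\chi_v\ge0$, and is zero otherwise.*

*Proof.* Realize $S_\chi\mathcal V$ as the derived direct image of a line bundle on the space of flags of quotients $\mathcal A\to\mathcal V_v\to\dots\to\mathcal V_1$. If $\chi_v\ge0$, apply Kempf vanishing. Otherwise, forgetting $\mathcal V_v$ is a $\mathbb P^r$-bundle. On its fibres the line bundle has degree $\chi_v\in[-r,-1]$, and hence no cohomology. ∎

Let $\mathsf Q$ be a finite quiver without oriented cycles, whose vertices are divided into *frozen* and *free* ones. Fix vector spaces $V_x$ of dimensions $v_x$. Let $R$ be the space of representations on them, and let $G=\prod_{x\text{ free}}GL(V_x)$. Write
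$$a_x:\bigoplus_{w\to x}V_w\to V_x,\qquad r_x=\sum_{w\to x}v_w-v_x,$$
and assume $r_x\ge0$ for free $x$.

Let $R^s\subset R$ be the open set where $a_x$ is onto for every free $x$. It consists of the representations generated by their frozen spaces. Put $Y=R^s/G$, with tautological bundles $\mathcal V_x$.

Order the vertices so that all arrows go forward. Then $Y$ is built one vertex at a time. A free vertex contributes the Grassmann bundle of quotients of $\bigoplus_{w\to x}\mathcal V_w$. A frozen vertex contributes the vector bundle $\operatorname{Hom}(\bigoplus_{w\to x}\mathcal V_w,V_x)$. In particular $Y$ is smooth.

We may merge the frozen vertices into one vertex of dimension one, splitting arrows according to bases of the frozen spaces. This exhibits $Y$ as a moduli space in the sense of King [Ki]. So $Y$ is projective over $\operatorname{Spec}k[R]^G$.

A finite-dimensional $G$-module $W$ defines a bundle $\mathcal W$ on $Y$. Call $W$ *small* if, for each free $x$, all entries of its $GL(V_x)$-weights are at least $-r_x$.

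We use standard facts on good filtrations [J, II.4 and II.A]. They are preserved by tensor products and by restriction to Levi subgroups. Let $\operatorname{gfd}W$ be the least length of a right resolution of $W$ by modules with good filtrations. In characteristic zero it is always zero.

**Proposition 2.2.** *Let $W$ be small.*

1. *$H^i(Y,\mathcal W)=0$ for $i>\operatorname{gfd}W$.*
2. *$H^0(Y,\mathcal W)=(k[R]\otimes W)^G$.*
3. *$k[R]^G$ is generated by the matrix entries of paths between frozen vertices.*

*Proof.* (1) First suppose that $W$ has a good filtration. We may assume $W=\bigotimes_xS_{\chi(x)}V_x$. Push forward along the last step of the tower, at the vertex $x$.

If $x$ is frozen, this tensors the bundle with symmetric powers of sums of earlier $\mathcal V_w$. If $x$ is free, Lemma 2.1 either kills the bundle or replaces $S_{\chi(x)}\mathcal V_x$ by $S_{\chi(x)}(\bigoplus_{w\to x}\mathcal V_w)$. In both cases there are no higher direct images, and the new factors have good filtrations and nonnegative weights. So the result is a sum of small modules with good filtrations. Induct on the number of vertices.

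In general, the dominant weights allowed by smallness form a saturated set. Truncating the injective hull of $W$ to a finite saturated subset embeds $W$ in a small module with a good filtration. The quotient is small. If $\operatorname{gfd}W>0$, the quotient has smaller gfd. Induct on $\operatorname{gfd}W$.

(2) A section is an equivariant map $f:R^s\to W$. The only divisors in $R\setminus R^s$ are the loci $\det a_x=0$ for free $x$ with $r_x=0$. Suppose $f$ has a pole, and take the last $x$ at which it does. Then $f$ is polynomial in the maps $b$ leaving $x$. Identify the source of $a_x$ with $V_x$. Equivariance gives
$$f(a_x,b)=a_x\cdot f(1,ba_x).$$
Since $r_x=0$, $W$ is a polynomial $GL(V_x)$-module. So the right side has no pole along $\det a_x=0$, a contradiction.

(3) Invariants of quivers are generated by the coefficients of characteristic polynomials of oriented cycles [D]. After merging the frozen vertices, every cycle passes through a one-dimensional space. Only traces survive, and these are products of entries of paths. ∎

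## 3. Proof of Theorem A

Let $S_i,P_i,I_i$ be the simple, indecomposable projective and indecomposable injective $A$-modules. Write $P_C\to C$ for a projective cover and $D$ for the $k$-dual.

### 3.1. An auxiliary category

Following [CS], consider surjections $[P\to C]$ of $A$-modules with $P$ projective. Let $\mathcal H$ be the category of these, with commutative squares as morphisms. Its indecomposable objects are

- the *free* objects $x_C=[P_C\to C]$, for $C$ indecomposable;
- the *frozen* objects $f_i=[P_i\to0]$.

An *$\mathcal H$-module* is a contravariant linear functor to finite-dimensional vector spaces. These are the modules over a finite-dimensional algebra. Let $L_x$ be its simple modules. Let $\mathsf Q$ be its quiver, with $\dim\operatorname{Ext}^1(L_w,L_x)$ arrows $w\to x$. Call a module *reduced* if it vanishes at every $x_{P_i}$.

For indecomposable $C$, let $C\to E$ be the minimal left almost split map, with cokernel $C'$. Thus $C'=\tau^{-1}C$, or $C'=0$ if $C$ is injective. For every $A$-module $N$,
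$$h(C,N)-h(E,N)+h(C',N)=m_C(N), \tag{2}$$
the multiplicity of $C$ as a summand of $N$. Lift $P_{C'}\to C'$ to $E$, and form
$$x_C\longrightarrow y_C=[P_C\oplus P_{C'}\to E]\longrightarrow z_C=[P_{C'}\to C'].$$

**Lemma 3.1.**

1. *$L_{x_C}$ has injective dimension at most two. For $j=1$ and $j=2$, the dimension of $\operatorname{Ext}^j(L_w,L_{x_C})$ is the multiplicity of $w$ in $y_C$ and in $z_C$, respectively.*
2. *$\mathsf Q$ has no oriented cycle.*
3. *If $U$ is reduced and $V$ is generated by its frozen spaces, then $\operatorname{Ext}^j(U,V)=0$ for $j\ge2$.*

*Proof.* (1) Consider a morphism $x_C\to[P\to B]$. If $C\to B$ is a split monomorphism, so is the whole morphism: lift a retraction and use that $P_C\to C$ is a cover. Otherwise $C\to B$ factors through $E$. Projectivity of $P_{C'}$ then gives a factorization through $y_C$.

So $x_C\to y_C$ is left almost split. Its cokernel is $z_C$. Hence
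$$0\to\mathcal H(z_C,-)\to\mathcal H(y_C,-)\to\mathcal H(x_C,-)$$
is the minimal projective resolution of a simple covariant functor. Apply $D$.

(2) The multiplicity of $f_i$ in $y_C$ is $h(P_C\oplus P_{C'},S_i)-h(E,S_i)$, which equals $m_C(S_i)$ by (2). So an arrow into $x_C$ starts either at $x_B$, for an irreducible map $C\to B$, or at $f_i$, when $C=S_i$.

Next let $P_i\to P$ be the minimal left almost split map in the category of projectives. It is the transpose of the minimal presentation of $DS_i$. So its cokernel is $\tau^{-1}S_i$, with projective cover $P$; both are zero if $S_i$ is injective. Every morphism out of $f_i$ that is not a split monomorphism factors through $[P\to\tau^{-1}S_i]$. Thus an arrow into $f_i$ starts at $x_{\tau^{-1}S_i}$.

The Auslander–Reiten quiver contains a path from $S_i$ to $\tau^{-1}S_i$. A cycle in $\mathsf Q$ would therefore give a cycle in the Auslander–Reiten quiver.

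(3) For an $A$-module $N$, define $\widetilde N[P\to C]=\operatorname{Hom}(P,N)$. This is exact in $N$, and
$$\widetilde P_i=\mathcal H(-,f_i),\qquad \widetilde I_i=D\mathcal H(x_{P_i},-).$$
An injective resolution of $N$ thus gives one of $\widetilde N$. It follows that $\operatorname{Ext}^*(U,\widetilde N)=0$ for reduced $U$.

The frozen spaces of $V$ form an $A$-module $N$. A projective presentation of $N$ gives a map $\widetilde N\to V$ that is the identity on frozen spaces. By hypothesis it is onto:
$$0\to F\to\widetilde N\to V\to0. \tag{3}$$
The module $F$ vanishes at frozen objects, so it has injective dimension at most two by (1). Hence $\operatorname{Ext}^j(U,V)=\operatorname{Ext}^{j+1}(U,F)=0$ for $j\ge2$. ∎

Morphisms $f_i\to[P\to C]$ are the maps $P_i\to\ker(P\to C)$. Consequently the largest submodule of $\widetilde N$ vanishing at the frozen objects is
$$[P\to C]\longmapsto\operatorname{Hom}(C,N). \tag{4}$$

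### 3.2. A smooth complete intersection

Define $\widehat M[P\to C]=\operatorname{Hom}(P,M)/\operatorname{Hom}(C,M)$. This module is reduced and generated by its frozen spaces. By (4), $\operatorname{Hom}(L_x,\widehat M)=0$ for free $x$.

Apply Section 2 to $\mathsf Q$, with $v_x=\dim\widehat M(x)$. Formula (2) gives the key identity
$$r_{x_C}=v_{y_C}-v_{x_C}=v_{z_C}+m_C(M). \tag{5}$$

Choose minimal relations for $\mathcal H$ on $\mathsf Q$. By the minimal bimodule resolution [BK], $\operatorname{Ext}^*(U,V)$ is computed by a complex with terms
$$C^j(U,V)=\bigoplus_{w,x}\operatorname{Hom}(U_w,V_x)^{\dim\operatorname{Ext}^j(L_w,L_x)}.$$
The summands of $C^2$ correspond to the relations. For $U=V$, the map $C^1\to C^2$ is the derivative of the relations at $V$.

Suppose $U$ is reduced. Apply Lemma 3.1(1) for free $x$, and Lemma 3.1(3) to $L_x$ for frozen $x$. We get
$$C^2(U,V)=\bigoplus_C\operatorname{Hom}(U_{z_C},V_{x_C}),\qquad C^{j}(U,V)=0\quad(j\ge3). \tag{6}$$

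The relations therefore define a section of $\mathcal R=\bigoplus_C\operatorname{Hom}(\mathcal V_{z_C},\mathcal V_{x_C})$ on $Y$. Let $Z$ be its zero scheme. It contains $\widehat M$. At any $V\in Z$, the cokernel of the derivative is $\operatorname{Ext}^2(V,V)$, which is zero by Lemma 3.1(3). So $Z$ is smooth, and the Koszul complex $\Lambda^\bullet\mathcal R^*$ resolves $\mathcal O_Z$.

### 3.3. Cohomology

Put $W=\bigoplus_CV_{z_C}\otimes V_{x_C}^*$, the module defining $\mathcal R^*$. Each basis vector of $V_{x_C}^*$ occurs in exactly $v_{z_C}$ basis vectors of $W$. So the $GL(V_{x_C})$-weights of $\Lambda^jW$ have entries at least
$$-v_{z_C}=-r_{x_C}+m_C(M). \tag{7}$$
In particular $\Lambda^jW$ is small.

The symmetric powers of $W$ have good filtrations, by the Cauchy filtration. The exact sequence
$$0\to\Lambda^jW\to\Lambda^{j-1}W\otimes W\to\dots\to S^jW\to0$$
then gives $\operatorname{gfd}\Lambda^jW\le j-1$ for $j\ge1$, by induction on $j$. Proposition 2.2 yields
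$$H^i(Y,\Lambda^j\mathcal R^*)=0\qquad\text{for }i\ge\max(j,1).$$
By the Koszul resolution, the ideal sheaf of $Z$ has no higher cohomology. Therefore
$$H^{>0}(Z,\mathcal O_Z)=0,\qquad k[R]^G\twoheadrightarrow H^0(Z,\mathcal O_Z). \tag{8}$$

Now write $\langle U,V\rangle=\sum_j(-1)^j\dim C^j(U,V)$ for reduced $U$. By adjunction, $\omega_Z=(\det C^1)^{-1}\otimes\det C^2$, evaluated on the tautological module. Counting exponents gives $\omega_Z=\bigotimes(\det\mathcal V_x)^{e_x}$, over free $x$ with $v_x>0$, where
$$e_x=\langle\widehat M,L_x\rangle-\langle L_x,\widehat M\rangle.$$
For $x=x_C$, the first term is $-m_C(M)$ by (5). Also $\langle L_x,\widehat M\rangle\le0$, because $\operatorname{Hom}(L_x,\widehat M)$ and $\operatorname{Ext}^2(L_x,\widehat M)$ vanish. So $e_{x_C}\ge-m_C(M)$.

By (7), the Koszul terms remain small after twisting by this character. The same argument now gives
$$H^{>0}(Z,\omega_Z)=0. \tag{9}$$

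### 3.4. Proof of part (1)

Restriction to the frozen objects gives a $GL(d)$-equivariant morphism $Z\to\operatorname{Rep}(A,d)$. On $Z$, a path between frozen vertices acts as an element of $A$. By (8) and Proposition 2.2(3),
$$X':=\operatorname{Spec}H^0(Z,\mathcal O_Z)$$
is a closed invariant subscheme of $\operatorname{Rep}(A,d)$. The map $\pi:Z\to X'$ is proper, because $Y$ is projective over an affine scheme. By (8), $R\pi_*\mathcal O_Z=\mathcal O_{X'}$.

Every orbit closure contains the semisimple module, so $X'$ is connected. Hence $Z$ is connected. Being smooth, it is irreducible, and so $X'$ is a normal variety. There are finitely many orbits, so $X'$ is the orbit closure of some module $N$.

A point of $Z$ over $N$ is a quotient (3) with $\dim F(x_C)=h(C,M)$. By (4), $h(C,M)\le h(C,N)$ for all $C$. Since $M\in X'$, semicontinuity gives the reverse inequalities. Formula (2) now gives $N\cong M$, so $X'=X$.

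The fibre over $M$ is the single point $\widehat M$. As $\pi_*\mathcal O_Z=\mathcal O_X$, the map $\pi$ is birational. By Grothendieck duality, the dualizing complex of $X$ is $R\pi_*\omega_Z[\dim Z]$. It lies in one degree by (9), so $X$ is Cohen–Macaulay. ∎

### 3.5. Proof of part (2)

In characteristic zero all Koszul terms are acyclic. By Proposition 2.2(2),
$$k[X]=\operatorname{coker}\big((k[R]\otimes W)^G\to k[R]^G\big).$$
By the fundamental theorems for general linear groups, tensor invariants are spanned by contractions. The relations among contractions are the antisymmetrizations of $v_x+1$ indices at a free vertex $x$.

Since $\mathsf Q$ is acyclic, this gives the following presentation of $k[X]$. The generators are the entries of paths with frozen ends and free interior vertices. The relations are

- the $(v_x+1)$-minors of the matrix of all such paths through $x$, for each free $x$;
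- the entries of $p\rho q$, where $\rho$ is a defining relation of $\mathcal H$, and $p,q$ are paths joining it to frozen vertices.

Let $\mathfrak a$ be the ideal generated by the minors in the theorem. It vanishes on $X$. Send each path to the matrix of the corresponding element of $A$, with entries in $k[\operatorname{Rep}(A,d)]/\mathfrak a$.

This kills relations of the second kind. For $x=x_C$, the matrix of paths through $x$ is induced by a composite
$$P''\to\ker(P_C\to C)\subset P_C\to P'$$
with $P',P''$ projective. It therefore factors through $\operatorname{Hom}(P^0,N)\to\operatorname{Hom}(P^1,N)$. So relations of the first kind are killed too.

We obtain a surjection $k[X]\to k[\operatorname{Rep}(A,d)]/\mathfrak a$. Its composite with restriction to $X$ is the identity, so it is an isomorphism. ∎

## 4. Proof of Theorem B: the enhanced cone

Let $X_\lambda\subset E_V=\operatorname{End}(V)\times V$ be the orbit closure of type $\lambda$. We use two facts from [AH] and [AHJ, §2].

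- A pair $(x,v)$ lies in $X_\lambda$ exactly when there is a flag with $xV_i\subset V_{i-1}$ of the following kind. Its dimension jumps are the column lengths of $\lambda'$ in decreasing order, followed by those of $\lambda''$ in increasing order. Its member of dimension $|\lambda'|$ contains $v$.
- $\dim X_\lambda=n^2-\sum c^2+|\lambda'|$, where $c$ runs over all these column lengths.

Let $a$ be the length of the longest column, and put $n'=n-a$. Define $\lambda^-$ as follows.

- **Case I:** $\lambda''$ has $a$ rows. Remove its first column.
- **Case II:** otherwise. Remove the first column of $\lambda'$.

Then
$$\dim X_\lambda-\dim X_{\lambda^-}=2an'\ \text{ in Case I},\qquad 2an'+a\ \text{ in Case II}. \tag{10}$$

We prove a stronger statement by induction on $n$. It is trivial for $n=0$.

**Proposition 4.1.** *$X_\lambda$ is normal with rational singularities. All $GL(V)$-weights of $\operatorname{Tor}^{\mathbb C[E_V]}_\bullet(\mathbb C[X_\lambda],\mathbb C)$ have entries in $[-a,a]$.*

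*Proof.* In Case I put $(U,W)=(V,V\oplus\mathbb C)$, so that $E_V=\operatorname{Hom}(W,U)$. In Case II put $(U,W)=(V^*,V^*)$ and transpose $x$, so that $E_V=\operatorname{Hom}(W,U)\times V$.

Let $\mathcal S$ and $\mathcal Q$ be the tautological subbundle and quotient on $\mathrm{Gr}=\mathrm{Gr}(n',U)$. Let $T\subset\mathrm{Gr}\times E_V$ be the subbundle where the map $W\to U$ lands in $\mathcal S$.

On $T$, the pair $(x,v)$ induces a pair on the subspace $\mathcal S$ of $V$ in Case I, and on the quotient $\mathcal S^*$ of $V$ in Case II. Passing to this pair is a surjection of vector bundles. Let $Z\subset T$ be the preimage of the bundle with fibre $X_{\lambda^-}$. The two cases are the geometric forms of the two actions of $\mathfrak u_{(1^a)}$ on the Hall bimodule of [LS].

By induction, $Z$ is a normal variety with rational singularities. The flag criterion shows that it maps properly onto $X_\lambda$. By (10), $\dim Z=\dim X_\lambda$.

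The minimal equivariant free resolution of $\mathbb C[X_{\lambda^-}]$ pulls back to a resolution of $\mathcal O_Z$ on $T$. It starts with $\mathcal O_T$. By induction its terms are sums of bundles $S_\chi\mathcal S$ with all $\chi_i\in[-a,a]$. Now
$$H^*(T,S_\chi\mathcal S)=H^*(\mathrm{Gr},S_\chi\mathcal S\otimes\operatorname{Sym}(W\otimes\mathcal S^*)),$$
with an extra factor $\mathbb C[V]$ in Case II. The bundle $\mathcal S^*$ is a quotient of $U^*$ with kernel of rank $a$. So Lemma 2.1 shows that there is no higher cohomology. Together with the Cauchy formula, it also shows that $\mathbb C[E_V]\to H^0(T,\mathcal O_T)$ is onto.

It follows that $H^{>0}(Z,\mathcal O_Z)=0$ and $H^0(Z,\mathcal O_Z)=\mathbb C[X_\lambda]$. Thus $Z\to X_\lambda$ is birational, and $X_\lambda$ is normal with rational singularities.

Moreover, $\mathbb C[X_\lambda]$ has a finite resolution by sums of the modules $H^0(T,S_\chi\mathcal S)$. It remains to bound the weights of their Tor groups. By the Koszul complex of $T$ [W, Theorem 5.1.2], these groups are sums of the spaces
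$$S_{\alpha^t}W\otimes H^*(\mathrm{Gr},S_\alpha\mathcal Q^*\otimes S_\chi\mathcal S).$$
Here $\alpha$ is a partition with at most $a$ rows and $\alpha_1\le\dim W\le n+1$.

Apply Bott's theorem to $(-\alpha_a,\dots,-\alpha_1,\chi)$. Any nonzero cohomology is $S_\gamma U$, with
$$\gamma_1=\max(-\alpha_a,\ \chi_1-a),\qquad\gamma_n=\min(\chi_{n'},\ n'-\alpha_1).$$
The terms involving $\chi$ are omitted if $n'=0$.

- If $\alpha_1\le n$, the weights of $S_\gamma U$ have entries in $[-a,0]$, and those of $S_{\alpha^t}W$ have entries in $[0,a]$.
- If $\alpha_1=n+1$, the two ranges are $[-a-1,0]$ and $[1,a]$.

In both cases the sums lie in $[-a,a]$. ∎

## 5. Proof of Theorem B: the exotic cone

Here the Grassmann bundle is replaced by a quotient by a symplectic group. We first need a bound for modules of covariants.

**Lemma 5.1.** *Let $V'$ be symplectic of dimension $2n'$, and let $\dim W=N=2n'+b$ with $b\ge2$. For the irreducible $Sp(V')$-module $V'_\chi$, put*
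$$M_\chi=(\operatorname{Sym}(W\otimes V')\otimes V'_\chi)^{Sp(V')},$$
*a module over $\operatorname{Sym}\Lambda^2W$. Suppose $\chi_1\le b-1$. Then $M_\chi$ is a maximal Cohen–Macaulay module on the variety of skew forms of rank at most $2n'$. Every $S_\gamma W$ in $\operatorname{Tor}_\bullet(M_\chi,\mathbb C)$ satisfies*
$$\gamma_1-\gamma_N\le\max(\chi_1,b-2).$$

*Proof.* Let $0\to\mathcal K\to W\to\mathcal Q\to0$ be the tautological sequence on the Grassmannian of rank $n'$ quotients. Sam, Snowden and Weyman [SSW, §3] show that
$$\operatorname{Tor}_i(M_\chi,\mathbb C)=\bigoplus_jH^j\big(S_\chi\mathcal Q\otimes\Lambda^{i+j}(\Lambda^2\mathcal K)\big).$$
The summands of this exterior power are the $S_\alpha\mathcal K$ with Frobenius symbol $\alpha=(c_1-1,\dots,c_s-1\mid c_1,\dots,c_s)$, where $\sum c_k=i+j$ and $c_1\le n'+b-1$.

Apply Bott's theorem to $(\chi,\alpha)$. The $n'$ numbers $\chi_l+n'-l$ lie in $[0,n'+b-2]$. Let $J$ be their complement among the integers of that interval, so $|J|=b-1$.

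Nonzero cohomology requires every $c_k-1$ to lie in $J$. Its degree $j$ is the number of pairs $(k,l)$ with $\chi_l+n'-l<c_k-1$. Hence
$$i=\sum_k\#\{e\in J:e\le c_k-1\}\le1+2+\dots+(b-1)=\binom b2.$$
This is the codimension of the variety of skew forms in question, which proves the first claim.

Bott's theorem also gives $\gamma_1=\max(\chi_1,c_1-n')$ and $\gamma_N\ge0$. We have $c_1-n'\le b-1$. If equality holds, then $\alpha$ has $n'+b$ nonzero rows, and so $\gamma_N\ge1$. This proves the second claim. ∎

Now let $V$ be symplectic of dimension $2n$. Let $E_V$ be the space of pairs $(x,v)$ with $x$ self-adjoint, and let $\mathbb X_\lambda\subset E_V$ be the exotic orbit closure. We use the following facts from [AH, §§2 and 6]; see also [LS, §2].

- The open orbit contains $(x\oplus x^t,v)$, where $V=U\oplus U^*$ and $(x,v)$ is an enhanced pair of type $\lambda$ on $U$.
- $\dim\mathbb X_\lambda=2\dim X_\lambda$.
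- The closure order is the dominance order on the sequences $(\lambda'_1,\lambda''_1,\lambda'_2,\lambda''_2,\dots)$.
- For the enhanced pair, $x$ has Jordan type $\lambda'+\lambda''$ on $U$, and type $(\lambda''_i+\lambda'_{i+1})_i$ on $U/\mathbb C[x]v$.

Define $a,n',\lambda^-$ and the two cases as in Section 4. Let $V'$ be symplectic of dimension $2n'$. For $\phi:V'\to V$, put $x=\phi\phi^*$ and $x'=\phi^*\phi$.

In Case I, let $H$ be the space of pairs $(\phi,v')$, and put $v=\phi v'$. In Case II, let $H$ be the space of pairs $(\phi,v)$, and put $v'=\phi^*v$. We get maps
$$E_{V'}\xleftarrow{\ p\ }H\xrightarrow{\ q\ }E_V,\qquad p=(x',v'),\quad q=(x,v).$$

**Lemma 5.2.** *As sets, $q(p^{-1}\mathbb X_{\lambda^-})=\mathbb X_\lambda$.*

*Proof.* Define skew forms on $V\oplus\mathbb C[t]$ by
$$\Omega_j((u,f),(u',f'))=\langle x^ju,u'\rangle+\langle f(x)v,u'\rangle+\langle u,f'(x)v\rangle.$$
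Compute on the representative in $U\oplus U^*$. The ranks of $x^j$ and $\Omega_j$ on the orbit of type $\lambda$ are $2\rho_j(\lambda)$ and $2\sigma_j(\lambda)$, where
$$\rho_j=\sum_i(\lambda'_i+\lambda''_i-j)_+,\qquad\sigma_j=\dim(x^jU+\mathbb C[x]v)=\lambda'_1+\sum_i(\lambda''_i+\lambda'_{i+1}-j)_+.$$
The partial sums of $(\lambda'_1,\lambda''_1,\dots)$ of lengths $2k$ and $2k+1$ are $\min_j(\rho_j+kj)$ and $\min_j(\sigma_j+kj)$. Also $\rho_0=\sigma_0=n$. So a nilpotent pair lies in $\mathbb X_\lambda$ if its ranks, for $j\ge1$, are at most these values.

For $j\ge1$ we have $\rho_j(\lambda)=\rho_{j-1}(\lambda^-)$. The difference $\sigma_j(\lambda)-\sigma_{j-1}(\lambda^-)$ is $0$ in Case I and $1$ in Case II; the latter uses $\lambda''_a=0$.

On $H$ we have $x^j=\phi\,x'^{\,j-1}\phi^*$. In Case I, $\Omega_j$ is a pullback of the form $\Omega_{j-1}$ of $(x',v')$. In Case II the same holds on the hyperplane $V\oplus t\mathbb C[t]$, so the rank increases by at most two. This proves the inclusion $\subset$.

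Conversely, take an enhanced pair of type $\lambda$ on $U$. Factor $x$ as $U\xrightarrow{\bar x}U'=xU\xrightarrow{\iota}U$. Put $V'=U'\oplus U'^*$ and $\phi=\iota\oplus\bar x^t$. Put $v'=v$ in Case I, and $v'=\bar xv$ in Case II.

In a normal basis [AHJ, §2], the pair on $U'$ is obtained by deleting the last box of every row in Case I, and the first box in Case II. So it has type $\lambda^-$, and the image contains the open orbit. The image is closed, because $q$ is the quotient by $Sp(V')$ onto a closed subvariety. ∎

The next statement completes the proof of Theorem B.

**Proposition 5.3.** *$\mathbb X_\lambda$ is normal and Cohen–Macaulay. For $n>0$, every $Sp(V)$-module $V_\chi$ in $\operatorname{Tor}^{\mathbb C[E_V]}_\bullet(\mathbb C[\mathbb X_\lambda],\mathbb C)$ has $\chi_1\le2a-1$.*

*Proof.* Induct on $n$. In Case I put $W=V\oplus\mathbb C$ and $b=2a+1$. Then $H=\operatorname{Hom}(W,V')$ and $E_V=\Lambda^2W^*$, and $q$ pulls back the symplectic form. In Case II the same holds with $W=V$ and $b=2a$, after multiplying both spaces by $V$.

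By the first fundamental theorem, $q$ is the quotient map onto a variety $D\subset E_V$ of codimension $\binom b2$. Thus $\dim D-\dim E_{V'}$ is $4an'$ in Case I and $4an'+2a$ in Case II. By (10),
$$\operatorname{codim}_D\mathbb X_\lambda=\operatorname{codim}_{E_{V'}}\mathbb X_{\lambda^-}=:c.$$

By induction, the minimal equivariant free resolution $F_\bullet$ of $\mathbb C[\mathbb X_{\lambda^-}]$ has length $c$. Consider $C_\bullet=(p^*F_\bullet)^{Sp(V')}$. Its terms are sums of modules $M_\chi$ with $\chi_1\le2a-1$, tensored with $\mathbb C[V]$ in Case II. By Lemma 5.1 they are maximal Cohen–Macaulay on $D$. By Lemma 5.2 the homology of $C_\bullet$ is supported in codimension $c$.

The Peskine–Szpiro acyclicity lemma now shows that $C_\bullet$ is a resolution. The depth lemma shows that
$$H_0(C_\bullet)=\mathbb C[p^{-1}\mathbb X_{\lambda^-}]^{Sp(V')}$$
is Cohen–Macaulay. Its support is $\mathbb X_\lambda$.

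The open set where $\operatorname{rank}x=2n'$ contains the open orbit. Over this set $\phi$ is injective and $\phi^*$ is surjective, so $p$ is smooth. Hence $H_0(C_\bullet)$ is generically reduced. Being Cohen–Macaulay, it is reduced, and so equals $\mathbb C[\mathbb X_\lambda]$.

All exotic orbits have even dimension, so the singular locus has codimension at least two. Serre's criterion gives normality.

Finally, the Tor groups of $\mathbb C[\mathbb X_\lambda]$ are subquotients of sums of those of the $M_\chi$. An entry of an $Sp(V)$-weight of $S_\gamma W$ is a difference of two entries of a $GL(W)$-weight. It is therefore at most $\gamma_1-\gamma_N$, which is at most $2a-1$ by Lemma 5.1. ∎

## 6. Proof of Theorem C

### 6.1. Arrays

Take $\ell\ge3$ rows indexed by $\mathbb Z/\ell$, with row $j+1$ below row $j$. Cut them into $r$ cyclic intervals, called *blocks*, each with more than $p+\sum m_k$ rows. Place block $i+1$ directly above block $i$. This is *stage* $1$. To pass from stage $k$ to stage $k+1$, transfer the top row of block $i_k$ to the bottom of block $i_k+1$.

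At each stage, row $j$ carries a variable $x_j$, and $X^{(i)}$ consists of the variables of block $i$. A transfer multiplies the variable of the transferred row by $t_{i_k}$.

If $j+1$ is the top row of block $i$, put $\alpha_j=x_j/(t_ix_{j+1})$. Otherwise call $j$ *internal* and put $\alpha_j=x_j/x_{j+1}$. The monomials $\alpha_j$ are the same at every stage.

An *array* assigns a weakly increasing word to each row. The arrays with $m_l$ letters $l$, for $k\le l\le p$, form the $\widehat{\mathfrak{sl}}_\ell$-crystal
$$B_k=B^{1,m_k}\otimes\dots\otimes B^{1,m_p}.$$
We use Kashiwara's tensor convention. The factor $B^{1,m_l}$ lists the rows containing $l$, and $e_j$ moves a letter from row $j+1$ to row $j$.

By RSK, each component for the internal operators has a unique highest element. It is the tuple of tableaux obtained by taking the plactic product of the rows of each block, from bottom to top. The character of the component is the corresponding product of Schur functions.

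### 6.2. Demazure sets

Let $\Lambda$ be a dominant affine weight, and let $u_\Lambda$ be the highest element of $B(\Lambda)$. A *$\Lambda$-set* is a subset $S\subset B_k$, with a function $w$ from $S$ to Laurent monomials, such that

- $u_\Lambda\otimes S$ is a union of Demazure crystals in distinct highest weight components of $B(\Lambda)\otimes B_k$;
- $w(e_jb)=\alpha_jw(b)$ whenever $e_j(u_\Lambda\otimes b)\ne0$.

Highest weight crystals are graded by the affine root lattice. So $w$ extends uniquely to these components, obeying the same rule. Put $\operatorname{ch}S=\sum_{b\in S}w(b)$. We need three facts.

**(D1)** *A $\Lambda$-set is a $(\Lambda+\Lambda')$-set for every dominant $\Lambda'$.*

Indeed, $u_{\Lambda'}$ tensored with a Demazure crystal is a disjoint union of Demazure crystals [Jo, LLM]. The condition on $w$ only becomes weaker.

**(D2)** *If $S$ is a $(\Lambda+m\Lambda_c)$-set, with $\Lambda$ dominant, then $c^m\otimes S$ is a $(\Lambda+m\Lambda_{c-1})$-set, with $w(c^m\otimes b)=x_c^mw(b)$.*

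The crystal $B^{1,m}$ is perfect, so $B(m\Lambda_{c-1})\otimes B^{1,m}\cong B(m\Lambda_c)$, with highest element $u\otimes c^m$ [KMN]. Hence $u_{\Lambda+m\Lambda_{c-1}}\otimes c^m$ generates a copy of $B(\Lambda+m\Lambda_c)$.

**(D3)** *If $S$ is a $\Lambda$-set and the coefficient of $\Lambda_j$ in $\Lambda$ is zero, then the closure $F_jS$ of $S$ under $f_j$ is a $\Lambda$-set. Moreover, $S$ meets each $j$-string in nothing, in its highest element, or in the whole string.*

Here $e_j$ and $f_j$ act on the second factor of $u_\Lambda\otimes b$. Both claims are then standard properties of Demazure crystals [Ka].

### 6.3. The induction

At stage $k$, let $c(i)$ be the top row of block $i$. Let $m(i)=m_l$ for the first $l\ge k$ with $i_l=i$, and let $m(i)=0$ if there is none. Put
$$\Lambda^{(k)}=\sum_im(i)\Lambda_{c(i)-1},\qquad H_k=H^{(i_k)}_{m_k}\cdots H^{(i_p)}_{m_p}1.$$
We construct $\Lambda^{(k)}$-sets $S_k\subset B_k$ with the following properties at stage $k$.

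1. $S_k$ is stable under the internal operators.
2. $\operatorname{ch}S_k=H_k$.
3. The highest elements of $S_k$ are the tuples $T$ admissible for steps $k,\dots,p$. On them, $w(T)=\operatorname{wt}(T)\prod_jx_j^{\text{length of row }j}$.

Start with $S_{p+1}$, the empty array of weight $1$. Given $S_{k+1}$, put $i=i_k$ and $c=c(i)$.

By the hypothesis on the $m_l$, the coefficient of $\Lambda_c$ in $\Lambda^{(k+1)}$ is at most $m_k$. Raise it to $m_k$ by (D1) and apply (D2). This shows that $S'=c^{m_k}\otimes S_{k+1}$ is a $\Lambda^{(k)}$-set.

Let $w_0$ be the longest element of the Weyl group generated by the internal nodes. Apply the operators $F_j$ along a reduced word for $w_0$, and call the result $S_k$. By (D3) it is a $\Lambda^{(k)}$-set. It has property 1, because Demazure crystals are stable under the $e_j$ and the $F_j$ satisfy the $0$-Hecke relations on them.

Each weight $w(b)$ is a monomial in the $t$'s times $\prod_jx_j^{\text{length of row }j}$. By the string property in (D3), $F_j$ therefore acts on characters as the Demazure operator $\pi_j$. Hence
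$$\operatorname{ch}S_k=\pi_{w_0}\big(x_c^{m_k}H_{k+1}[X^{(i)}-x_c,\ X^{(i+1)}+t_ix_c]\big).$$
For $g$ symmetric in every block, $\pi_{w_0}(x_c^dg)=h_d[X^{(i)}]\,g$. Comparing with (1) proves property 2.

The set $S_k$ arises from $S'$ by lowering operators, so the two sets have the same highest elements. A tuple $T$ lies in $S'$ exactly when all its letters $k$ are in row $c$, and erasing them gives an element of $S_{k+1}$.

By property 1 for $S_{k+1}$, the last condition can be tested on the highest element of the component at stage $k+1$. At that stage the row $u_k$ lies at the bottom of block $i+1$. So this highest element is exactly the tuple produced by step $k$ of the rule. The change of variable in row $c$ contributes $t_i^{|u_k|}$. This proves property 3.

Finally, decomposing $S_1$ into components for the internal operators gives
$$H_1=\sum_{T\text{ admissible}}\operatorname{wt}(T)\prod_is_{\operatorname{shape}T^{(i)}}[X^{(i)}].$$
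Each block has more variables than the total degree, so this is an identity of symmetric functions. ∎
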